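# Linear non-redundancy: Mal'tsev extensions suffice in every arity and are necessary in arity three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite relation with a Mal'tsev extension, possibly infinite, has an extension in a finite nilpotent group, and therefore has linear non-redundancy. This proves a conjecture of Brakensiek, Guruswami, Jansen, Lagerkvist and Wahlström in all arities. In arity three we also prove the converse: a ternary relation has linear non-redundancy if and only if it has an Abelian extension. This gives the first superlinear lower bounds for the predicates BCK and BoolBCK. The group-theoretic theorem behind the first result also shows that, for every fixed number of players, perfect quantum play in XOR games is decidable in polynomial time and needs only finite dimension.

## 1. Introduction

Let $R\subseteq D^r$ be a nonempty relation on a finite set. An instance of $\mathrm{CSP}(R)$ is *non-redundant* if, for each constraint, some assignment violates that constraint and no other. Let $\mathrm{NRD}(R,n)$ be the largest number of constraints in such an instance on $n$ variables. This parameter governs CSP sparsification [BG], and a central problem is to determine when it is $O(n)$.

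An *extension* of $R$ is a relation $S\subseteq A^r$ with $D\subseteq A$ and $S\cap D^r=R$. It is a *Mal'tsev extension* if $S$ is preserved by an operation $m$ with $m(x,y,y)=m(y,y,x)=x$. It is an *extension in the group* $A$ if $S$ is a coset of a subgroup of $A^r$. Group extensions are Mal'tsev extensions.

A finite Mal'tsev extension gives linear non-redundancy [LW, BCK]. The candidate characterization discussed in [BGP] is that $\mathrm{NRD}(R,n)=O(n)$ exactly when $R$ has a Mal'tsev extension of any cardinality. The previous results on its two directions are as follows.

* **Sufficiency.** Conjecture 8.1 of [BGJLW1] says that an infinite Mal'tsev extension can be replaced by a finite one. It was proved for $|D|=2$ in [BGJLW1] and for $r\le3$ in [BGP]. Both proofs produce Abelian extensions, which need not exist when $r\ge4$ [BGP].
* **Necessity.** This was known for binary relations [BCK] and Boolean ternary relations [CJP]. The main test cases have been BCK, the five non-identity permutations of $\{0,1,2\}$, and BoolBCK, the corresponding five permutation matrices. Their best upper bounds are $O(n^{4/3})$ and $O(n^{3/2}\log^{5/2}n)$. No superlinear lower bound was known for either [BCG+, BGJLW2].

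We prove sufficiency in general, and necessity for all ternary relations.

**Theorem 1.** *For every $r$ there is $d(r)$ such that every $R\subseteq D^r$ with a Mal'tsev extension has an extension in a finite nilpotent group of class less than $d(r)$. In particular, $\mathrm{NRD}(R,n)=O_R(n)$. For fixed $r$, the existence of a Mal'tsev extension is decidable in polynomial time.*

**Theorem 2.** *Let $R\subseteq D^3$. If $R$ has an extension in an Abelian group, then $\mathrm{NRD}(R,n)=O(n)$. Otherwise $\mathrm{NRD}(R,n)/n\to\infty$.*

The first assertion of Theorem 2 is known; the second is new. The three even $3\times3$ permutation matrices have the same sum as the three odd ones, so BCK has no Abelian extension. Hence $\mathrm{NRD}(\mathrm{BCK},n)=\omega(n)$. Replacing each variable by its three indicator bits gives the same conclusion for BoolBCK.

Bene Watts and Helton [BWH] proved the next theorem for $k=3$, using GHZ strategies. Those strategies do not suffice for four players [TZ+].

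**Theorem 3.** *Every $k$-player XOR game with a perfect commuting-operator strategy has a perfect finite-dimensional tensor-product strategy. For each fixed $k$, the existence of such a strategy is decidable in polynomial time.*

Theorems 1 and 3 come from an Artin–Rees property of free groups. Write $\gamma_1G=G$ and $\gamma_{c+1}G=[\gamma_cG,G]$. For a pointed set $X$, let $F(X)$ be the free group on $X$ with the base point set equal to $1$.

A *system of arity $r$* is a pointed set $E$ with pointed surjections $\pi_i:E\to V_i$ for $i\in[r]$. Put
$$G=F(E),\qquad K_i=\ker\bigl(G\to F(V_i)\bigr),\qquad K_S=\bigcap_{i\in S}K_i,\qquad K=K_{[r]},$$
with $K_\emptyset=G$.

**Theorem 4.** *For all $r,c$ there is $d$ such that every finite system of arity $r$ satisfies*
$$\bigcap_{i=1}^r K_i\,\gamma_dG\ \subseteq\ K\,\gamma_cG.$$

Section 2 proves Theorem 4, and Section 3 deduces Theorems 1 and 3. Section 4 proves Theorem 2 and can be read independently. The two main outside inputs are Curtis's connectivity theorem (Section 2) and Otto's theorem on acyclic finite covers (Section 4).

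## 2. The Artin–Rees theorem

In this section systems may be infinite. We first obtain a constant $d$ depending on the system, and remove the dependence at the end.

A tower of groups $\cdots\to A^2\to A^1$ is *null* if for every $c$ some map $A^d\to A^c$ is trivial. Null towers are closed under subquotients and extensions. A tower of simplicial groups is *negligible* if, for each $q$, its tower of $q$-th homotopy groups is null.

We use the following classical results.

* **Curtis [Cu].** If $X$ is a connected free simplicial group, then $\pi_q(\gamma_cX)=1$ for $c>2^q$. In particular, the tower $\gamma_cX$ is negligible. Here "free" means degreewise free, with bases preserved by the degeneracies.
* **Quillen [Qu].** A bisimplicial group has a natural first-quadrant spectral sequence $E^2_{pq}=\pi_p^{h}\pi_q^{v}$ converging to the homotopy groups of its diagonal.
* **Dold [Do].** Chain homotopies correspond to simplicial homotopies of simplicial Abelian groups, and any functor applied degreewise preserves simplicial homotopies.

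The plan is to place $G$ inside a connected simplicial group, where Curtis's theorem applies, and to extend that theorem to intersections of the kernels by induction on $r$.

### 2.1 Connected systems and a retraction

Call a system *connected* if $K_1\cdots K_r=G$. Equivalently, the equivalence relation on $E$ generated by the fibres of the $\pi_i$ has one class.

For a pointed set $Y$ and a free group $\Gamma$, let $Y\otimes\Gamma$ be the free product of copies of $\Gamma$ indexed by the non-base points of $Y$. If $Y$ is a system, this is the group of a wedge of copies of $Y$, and it is connected if $Y$ is. Every homomorphism $\Gamma\to\Gamma'$ induces a homomorphism $Y\otimes\Gamma\to Y\otimes\Gamma'$ respecting all $r$ kernels.

Given any system, choose a representative of each class of the equivalence relation above, using the base point for its own class. Let $X$ be the set of representatives. Replace every other generator $e$ by $ex^{-1}$, where $x$ represents $e$, and make the corresponding change in each $F(V_i)$. The maps $G\to F(V_i)$ then take the form
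$$\Lambda*F(Y)\longrightarrow\Lambda*F(Y_i).\tag{1}$$
Here $\Lambda=F(X)$, and $Y=E/X\to Y_i=V_i/\pi_i(X)$ is a connected system.

The normal closure $L$ of $F(Y)$ equals $K_1\cdots K_r$. It is free on the conjugates $y^\lambda$, $\lambda\in\Lambda$. Thus $L=Y\otimes\Gamma$, where $\Gamma$ is free on symbols $t^\lambda$. In particular, $(L;K_1,\dots,K_r)$ is a connected system.

Identify $\Gamma_{\rm ab}$ with $\mathbb Z\Lambda$, and let $I$ be the augmentation ideal.

**Lemma 5.** *For each $k\geq1$ there is an idempotent endomorphism $\rho_k$ of $\Gamma$ whose kernel on $\Gamma_{\rm ab}$ is $I^k$. For every pointed set $Y$, the induced endomorphism of $L=Y\otimes\Gamma\le G=\Lambda*F(Y)$ satisfies:*

1. *$\rho_k(w)\equiv w\pmod{\gamma_{k+1}G}$ for all $w\in L$;*
2. *$\rho_k(L\cap\gamma_{2kd^2}G)\subseteq\gamma_dL$ for all $d$.*

*Proof.* Let $x$ range over a basis of $\Lambda$. We have $[t,x]^\lambda=(t^\lambda)^{-1}t^{x\lambda}$. Since the Cayley graph of $\Lambda$ is a tree, $t$ and the elements $[t,x]^\lambda$ form a basis of $\Gamma$. Iterating gives the basis
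$$\{[t,x_1,\dots,x_j]:0\le j<k\}\ \cup\ \{[t,x_1,\dots,x_k]^\lambda\}.$$
Let $\rho_k$ fix the first set and kill the second. The second set maps to the elements $(x_1-1)\cdots(x_k-1)\lambda$, which span $I^k$.

The kernel $\Omega$ of $\rho_k$ on $L$ is normal in $G$ and lies in $\gamma_{k+1}G$. This proves (1).

For (2), put $N=L/\Omega\gamma_dL$ and $Q=\Lambda\ltimes N$. The ideal $I^k$ kills $N_{\rm ab}$. The module $\gamma_jN/\gamma_{j+1}N$ is a quotient of $N_{\rm ab}^{\otimes j}$, so $I^{jk}$ kills it. Hence $N$ lies in the $m$-th centre of $Q$, where $m=kd^2$.

It follows that $\gamma_m\Lambda$ centralizes $N$ and is normal in $Q$. The quotient $Q/\gamma_m\Lambda$ has class less than $2m$, so $N\cap\gamma_{2m}Q=1$. Thus $L\cap\gamma_{2m}G\subseteq\Omega\gamma_dL$. Apply $\rho_k$. ∎

### 2.2 The cone

Let $\hat G=F(E\wedge\Delta^1)$, where the simplicial interval is pointed at one end. Then $\hat G_n=G*G^{*n}$, and the first factor is a constant simplicial subgroup. Both face maps $\hat G_1\to\hat G_0=G$ are the identity on the first factor. On the second factor, one is the identity and the other is trivial.

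Let $\hat K_i$ be the normal closure in $\hat G$ of the subgroup $K_i$ of the first factor. Put
$$\hat K_S=\bigcap_{i\in S}\hat K_i,\qquad \hat L=\hat K_1\cdots\hat K_r,\qquad\hat\Lambda=\hat G/\hat L.$$
Both $\hat G$ and $\hat\Lambda$ are connected free simplicial groups. In degree $n$ we are in situation (1), with the same $Y$ and with $\Lambda*G^{*n}$ in place of $\Lambda$. So each $\hat L_n$ is a connected system, and Lemma 5 applies in each degree. The maps $\rho_k$ need not be simplicial.

**Lemma 6.** *Let $S\subseteq[r]$ and $J=\hat L\cap\hat K_S$. The tower $A^c=J\cap\gamma_c\hat G$ is negligible if and only if the tower $B^c=J\cap\gamma_c\hat L$ is negligible.*

*Proof.* Put $M=\mathbb Z\hat\Lambda$, with augmentation ideal $I$.

*Step 1: $\pi_q(I^k)=0$ for $q<k$.* For $k=1$ this holds because $\hat\Lambda$ is connected. Degreewise, $I$ is a free right $M$-module. Therefore the bar construction with terms $I\otimes M^{\otimes p}\otimes I^{k-1}$ resolves $I\otimes_M I^{k-1}=I^k$. Each term is $(k-1)$-connected, by induction and the Künneth theorem. So is $I^k$.

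*Step 2: for any functor $\Psi$ from free Abelian groups to Abelian groups, the tower*
$$Z^k=\ker\bigl(\Psi(M)\to\Psi(M/I^k)\bigr)$$
*is negligible.* By Lemma 5, $M\to M/I^k$ is degreewise split. In the normalized chain complex of $I^k$, take all chains of degree less than $k$, together with a complement to the cycles in degree $k$. By Step 1 this is an acyclic subcomplex $C$. It is degreewise a summand, so $M\to M/C$ is a homotopy equivalence. It remains one after applying $\Psi$.

The map $M/C\to M/I^k$ is an isomorphism in simplicial degrees less than $k$. Hence the surjection $\Psi(M)\to\Psi(M/I^k)$ is an isomorphism on $\pi_q$ for $q\le k-2$. Thus $\pi_qZ^k=0$ for $q\le k-3$.

*Step 3: for fixed $d$, the tower $A^cB^d/B^d$ is negligible.* As simplicial groups, $\hat L_{\rm ab}=F(Y)_{\rm ab}\otimes M$. By the Magnus–Witt theorem,
$$\gamma_j\hat L/\gamma_{j+1}\hat L=\mathrm{Lie}^j\bigl(F(Y)_{\rm ab}\otimes M\bigr).$$
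Fix $j$. For a free group $\Gamma$, let $\Psi(\Gamma_{\rm ab})$ be the image of $K_S(Y\otimes\Gamma)\cap\gamma_j(Y\otimes\Gamma)$ in $\mathrm{Lie}^j(F(Y)_{\rm ab}\otimes\Gamma_{\rm ab})$. Every linear map of free Abelian groups lifts to the free groups, so $\Psi$ is a well-defined subfunctor. We have $B^j/B^{j+1}=\Psi(M)$.

Let $U^c$ be the image of $A^c\cap B^j$ in $\Psi(M)$. In each degree, $Z^k$ is the kernel of the map induced by $\rho_k$. Lemma 5(2) therefore gives $U^{2k(j+1)^2}\subseteq Z^k$.

Conversely, suppose $w\in B^j$ represents an element of $Z^k$. Then $w\rho_k(w)^{-1}$ represents the same element, and it lies in $A^{k+1}\cap B^j$ by Lemma 5(1). Thus $Z^k\subseteq U^{k+1}$.

By Step 2, $U^c$ is negligible. The tower $A^cB^d/B^d$ is an iterated extension of these towers for $j<d$, which proves the claim.

*Step 4.* Note that $B^c\subseteq A^c$. Fix $q$ and $c$.

Suppose $B^\bullet$ is negligible. Choose $d\ge c$ with $\pi_qB^d\to\pi_qB^c$ trivial. By Step 3, for large $c'$ the image of $\pi_qA^{c'}$ in $\pi_qA^d$ comes from $\pi_qB^d$. It therefore dies in $\pi_qA^c$.

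Suppose $A^\bullet$ is negligible. By Step 3, for large $c'$ the map $\pi_{q+1}(A^{c'}B^c/B^c)\to\pi_{q+1}(A^c/B^c)$ is trivial. The boundary map to $\pi_qB^c$ factors through it, so $\pi_qB^c\to\pi_q(A^{c'}B^c)$ is injective. Choose $d\geq c'$ with $\pi_qA^d\to\pi_qA^{c'}$ trivial. Then $\pi_qB^d\to\pi_qB^c$ is trivial. ∎

### 2.3 Obstruction groups

The following construction is a form of Loday's nerve of a group with several normal subgroups [Lo]. We prove the properties we need.

Let $A$ be a subgroup of a group with normal subgroups $K_1,\dots,K_r$. For $0\le j\le r$, define a simplicial group by
$$C^j(A)_m=\bigl\{g:\{0,\dots,m\}^j\to A\ :\ g(x)K_i\text{ is independent of }x_i\text{ for each }i\le j\bigr\}.$$
Simplicial operators act by precomposition in all variables at once. If $A$ is itself simplicial, take the diagonal. Put $H^j_q(A)=\pi_qC^j(A)$. For $B$ normal in $A$, put $H^j_q(A,B)=\pi_q\bigl(C^j(A)/C^j(B)\bigr)$.

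Fixing $x_j$ gives a natural surjection
$$C^j(A)\longrightarrow C^{j-1}(A)/C^{j-1}(A\cap K_j).\tag{2}$$
Its kernel is the diagonal of $(m,m')\mapsto C^{j-1}(A\cap K_j)_m^{\,m'+1}$, which is contractible in the $m'$ direction. So (2) is a weak equivalence. We obtain a long exact sequence
$$\cdots\to H^{j-1}_q(A\cap K_j)\to H^{j-1}_q(A)\to H^j_q(A)\to H^{j-1}_{q-1}(A\cap K_j)\to\cdots\tag{3}$$
ending with a surjection onto $H^j_0(A)$. Taking the quotient of (2) for $A$ by (2) for $B$ gives the same sequence for pairs.

**Lemma 7.**

1. *If $A$ is an ordinary group, then $H^r_q(A)=1$ for $q\ge\max(1,r-1)$.*
2. *Suppose two homomorphisms respect all $r$ normal subgroups and agree modulo one of them. Then they induce the same map on $H^r_q$.*
3. *Let $A^c$ be a descending tower of simplicial subgroups such that $A^c\cap K_S$ is negligible for every $S\subsetneq[r]$. Then $H^r_q(A^c)$ is null for $q<r$. Moreover, $H^r_{q+r}(A^c)$ is null if and only if $\pi_q(A^c\cap K_{[r]})$ is null.*

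*Proof.* (1) By (2), $C^1(A)$ is equivalent to the discrete group $A/(A\cap K_1)$. The map $H^1_0(A\cap K_2)\to H^1_0(A)$ is injective, so $H^2_q(A)=1$ for $q\ge1$. Continue by induction using (3).

(2) The definition of $C^r$ is symmetric in the indices, so we may assume that the maps agree modulo the $r$-th subgroup. They then agree on the right side of (2) for $j=r$.

(3) Put $T_j=\{j+1,\dots,r\}$. By induction on $j$, sequence (3) shows that $H^j_q(A^c\cap K_T)$ is null for all $q$ and all $T\subsetneq T_j$. Hence each boundary map
$$H^j_q(A^c\cap K_{T_j})\to H^{j-1}_{q-1}(A^c\cap K_{T_{j-1}})$$
has null kernel and cokernel, where groups in negative degrees are trivial. Compose these $r$ maps. ∎

### 2.4 The induction

**Proposition 8.** *For every $r\ge1$:*

*(a) For every connected system of arity $r$ and every $q$, the tower $H^r_q(\gamma_cG)$ is null.*

*(b) For every system of arity $r$, the tower $\hat K_{[r]}\cap\gamma_c\hat G$ is negligible.*

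*Proof.* Induct on $r$. Take any system of arity $r$. For nonempty $S\subsetneq[r]$, the tower $\hat K_S\cap\gamma_c\hat G$ is negligible by (b) in smaller arity. The tower $\hat L\cap\gamma_c\hat G$ is the kernel of the surjection $\gamma_c\hat G\to\gamma_c\hat\Lambda$, so it is negligible by Curtis's theorem. By Lemma 6, the tower $\gamma_c\hat L$ satisfies the hypothesis of Lemma 7(3).

We also have the spectral sequence
$$E^2_{pq}=\pi_p\bigl(n\mapsto H^r_q(\gamma_c\hat L_n)\bigr)\ \Longrightarrow\ H^r_{p+q}(\gamma_c\hat L).\tag{4}$$

We prove (a) by induction on $q$, for all connected systems simultaneously. By Lemma 7(1), we may assume $q<r$.

Every $\hat L_n$ is a connected system, so the rows of (4) below row $q$ are null. The target $H^r_q(\gamma_c\hat L)$ is null by Lemma 7(3). No differential leaves $E_{0q}$, and those entering it come from lower rows. Hence $E^2_{0q}$ is null.

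Since the given system is connected, $\hat L_0=G$. So $E^2_{0q}$ is the coequalizer of the two face maps
$$H^r_q(\gamma_c\hat L_1)\rightrightarrows H^r_q(\gamma_cG).$$
It remains to show that these maps are equal.

Write each basis element $e$ of $G$ as $k_1(e)\cdots k_r(e)$ with $k_i(e)\in K_i$. For $0\le j\le r$, let $f_j:G*G\to G$ be the identity on the first factor and send $e$ in the second factor to $k_1(e)\cdots k_j(e)$. Each $f_j$ respects all the kernels and carries $\gamma_c\hat L_1$ into $\gamma_cG$. The maps $f_{j-1}$ and $f_j$ agree modulo $K_j$, and $f_0,f_r$ are the two face maps. Lemma 7(2) now proves (a).

For (b), apply (a) to every $\hat L_n$. All terms $E^2_{pq}$ in (4) are null, so all $H^r_q(\gamma_c\hat L)$ are null. By Lemma 7(3), $\hat K_{[r]}\cap\gamma_c\hat L$ is negligible. Lemma 6 gives (b). ∎

### 2.5 Proof of Theorem 4

Induct on $r$, allowing infinite systems and letting $d$ depend on the system. The case $r=1$ is trivial.

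*Connected systems.* Put $B=B^c=\gamma_cG$ and $W=W^c=\bigcap_{S\subsetneq[r]}K_SB$. For every proper $S$, inclusion identifies $(W\cap K_S)/(B\cap K_S)$ with $W/B$. For $S=[r]$, it identifies this quotient with $KB/B$.

Apply (3) for pairs. For $j\ge1$ and $T\subsetneq T_j$, all groups $H^j_q(W\cap K_T,B\cap K_T)$ vanish. For $T=T_j$, we obtain natural isomorphisms
$$W/KB\cong H^1_0(W\cap K_{T_1},B\cap K_{T_1})\cong\cdots\cong H^r_{r-1}(W,B).$$
By Lemma 7(1), $H^r_{r-1}(W)=1$. So $W/KB$ embeds naturally in $H^r_{r-2}(B)$.

By Proposition 8(a), the tower $W^c/KB^c$ is null. That is, $W^{c'}\subseteq K\gamma_cG$ for some $c'$. By the induction hypothesis, $\bigcap_iK_i\gamma_dG\subseteq W^{c'}$ for some $d$.

*General systems.* Use the form (1). By the connected case, choose $a$ with $\bigcap_iK_i\gamma_aL\subseteq K\gamma_cL$. Put $d=2ca^2$, and let $w\in\bigcap_iK_i\gamma_dG$.

The image of $w$ in $\Lambda$ lies in $\gamma_d\Lambda$. Dividing by this image, we may assume $w\in L$. The map $\rho_c$ commutes with each $Y\otimes\Gamma\to Y_i\otimes\Gamma$. Applying Lemma 5(2) to each $Y_i$ gives
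$$\rho_c(w)\in\bigcap_iK_i\gamma_aL\subseteq K\gamma_cG.$$
By Lemma 5(1), $w\in K\gamma_cG$.

*Uniformity.* Apply this result to the wedge of all finite systems of arity $r$, one from each isomorphism class. Every finite system is a retract of the wedge, so the same $d$ works for all of them. ∎

## 3. Finite extensions and XOR games

In this section $F(D)$ is free on all of $D$. A finite family $E$ of $r$-tuples over $D$ becomes a system after adding a base point and letting $V_i$ consist of the values used in coordinate $i$. Then $P=G/K$ is the subgroup of $F(D)^r$ generated by the tuples.

Let $d=d(r)\geq2$ come from Theorem 4 with $c=2$. Each $F(V_i)$ is a retract of $F(D)$, so
$$P\cap\bigl(\gamma_dF(D)\bigr)^r\subseteq[P,P].\tag{5}$$

An *alternating product* is a product $t_1t_2^{-1}t_3\cdots t_{2\ell+1}$. The alternating products of a nonempty subset of a group form the smallest coset containing it.

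The centrality argument in the next proof is in the spirit of Kearnes and Szendrei's analysis of critical relations [KS].

**Lemma 9.** *Let $E$ consist of a family $R$ and one further tuple $h$. If some word in $K$ has exponent sum $1$ in $h$, then $h$ is an alternating product of members of $R$ in $F(D)^r$.*

*Proof.* View $E$ as an $r$-partite hypergraph. Killing the generators in the other components, we may assume that it is connected. The hypothesis implies that the incidence vector of $h$ is an integer combination of those of $R$.

For $r=1$, the tuple $h$ therefore occurs in $R$. For $r=2$, the endpoints of $h$ are joined by a path in $R$, and the alternating product along this path is $h$.

Let $r\ge3$, and induct on $r$. Choose $b\in R$ and put
$$F_i=\langle e_ib_i^{-1}:e\in E\rangle,\qquad Q=\langle eb^{-1}:e\in E\rangle,\qquad Q_0=\langle tb^{-1}:t\in R\rangle.$$
The group $Q\le\prod_iF_i$ is the image of the connected system obtained by making $b$ the base point. The given relation persists in that system, so $Q=Q_0[Q,Q]$. We must show that $Q=Q_0$.

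By induction, for each $j$ there is $p_j\in Q_0$ agreeing with $hb^{-1}$ outside coordinate $j$. In particular, $Q$ and $Q_0$ have the same projection to any two coordinates. The element $\varepsilon_j=p_j^{-1}hb^{-1}$ is supported on coordinate $j$, and $\varepsilon_1\varepsilon_j^{-1}\in Q_0$. Since $Q_0$ projects onto $F_1$, the subgroup $N=Q_0\cap F_1$ is normal in $\prod_iF_i$.

By connectedness, $F_1$ is generated by first coordinates of elements $p\in Q$ that are trivial in some coordinate $j\ne1$. We may take each such $p$ in $Q_0$. Then
$$[\varepsilon_1,p]=[\varepsilon_1\varepsilon_j^{-1},p]\in N.$$
So $\varepsilon_1$ is central modulo $N$. Since $Q=\langle Q_0,\varepsilon_1\rangle$, it follows that $[Q,Q]\subseteq Q_0$. Thus $Q=Q_0$. ∎

**Lemma 10.** *For fixed $r$ and $d$, membership in a subgroup of $(F(D)/\gamma_d)^r$ is decidable in polynomial time. Here $D$ is part of the input, and elements are given as words.*

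*Proof.* Represent elements by their Magnus expansions truncated below degree $d$. These have polynomially many coefficients, and an element lies in $\gamma_j$ exactly when its terms of degrees $1,\dots,j-1$ vanish.

Let $U$ be the subgroup. Suppose we have generators $u_1,\dots,u_m$ of $U\cap\gamma_j$ and a target in $\gamma_j$. Taking degree-$j$ terms is a homomorphism on $\gamma_j$. By integer linear algebra, we either reject or multiply the target by an element of $U$ to move it into $\gamma_{j+1}$.

We also compute a basis of the integer relations among the degree-$j$ terms of the $u_s$. The group $U\cap\gamma_{j+1}$ is generated by the corresponding products $\prod_s u_s^{a_s}$ and the iterated commutators of the $u_s$ of lengths $2,\dots,d-1$. Powers are computed by the binomial formula.

Each round takes time polynomial in the current data, and there are fewer than $d$ rounds. ∎

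**Proof of Theorem 1.** Let $N=F(D)/\gamma_dF(D)$, and let $C\subseteq N^r$ be the coset generated by $R$. We claim that $R$ has a Mal'tsev extension if and only if $C\cap D^r=R$. The "if" direction is immediate.

Suppose $R$ has a Mal'tsev extension $S$, and let $h\in C\cap D^r$. Some alternating product $u$ of members of $R$ satisfies $u^{-1}h\in(\gamma_dF(D))^r$. Apply (5) to the family consisting of $R$ and $h$. It gives a word in $K$ with exponent sum $1$ in $h$. By Lemma 9,
$$h=t_1t_2^{-1}\cdots t_{2\ell+1}\quad\text{in }F(D)^r,\qquad t_s\in R.$$
In each coordinate, this word reduces to one letter by deleting pairs of equal adjacent letters.

The Catalan theorem of [BGJLW1] says that a relation preserved by a Mal'tsev operation is preserved by operations $\varphi_1,\varphi_3,\varphi_5,\dots$ with two properties: $\varphi_1(x)=x$, and deleting two equal adjacent arguments does not change the value. Hence $h=\varphi_{2\ell+1}(t_1,\dots,t_{2\ell+1})\in S\cap D^r=R$. This proves the claim. With Lemma 10, it also gives the algorithm.

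By Mal'cev's theorem [Ma], subgroups of finitely generated nilpotent groups are closed in the profinite topology. Since $D^r\setminus R$ is finite, $N$ has a finite quotient $A$ into which $D$ injects and for which the image of $C$ still meets $D^r$ exactly in $R$. This is the required extension.

Finally, add the constraints of a non-redundant instance one at a time. The solution sets in $A^n$ strictly decrease, and each is a coset or is empty. So there are at most $n\log_2|A|+1$ constraints. ∎

**Proof of Theorem 3.** An XOR game is a finite family $E$ of question tuples $e=(e_1,\dots,e_k)$ over a set $D$, with signs $s_e\in\{\pm1\}$. A perfect commuting-operator strategy consists of self-adjoint unitaries $A_{i,v}$, commuting for distinct players $i$, and a unit vector $\psi$ such that
$$\prod_iA_{i,e_i}\,\psi=s_e\psi\qquad(e\in E).$$

Such a strategy gives a representation of $F(D)^k$ in which $\psi$ is a common eigenvector of $P$. So $e\mapsto s_e$ extends to a character $\chi$ of $P$. By (5), $\chi$ descends to the image of $P$ in $(F(D)/\gamma_d)^k$, where $d=d(k)$.

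Conversely, suppose that $e\mapsto s_e$ defines a character $\chi$ on this image. Apply Mal'cev's theorem to $\ker\chi$. It shows that $\chi$ descends to the image $\bar P$ of $P$ in $Q^k$, for some finite quotient $Q$ of $F(D)$.

Let $U_v$ be left multiplication by $v$ on $\mathbb C[Q]$, and put $\xi=\sum_{p\in\bar P}\chi(p)|p\rangle\in\mathbb C[Q]^{\otimes k}$. Both $\bigotimes_iU_{e_i}$ and its inverse multiply $\xi$ by $s_e$. Give each player one more qubit and put
$$A_{i,v}=|1\rangle\langle0|\otimes U_v+|0\rangle\langle1|\otimes U_v^{-1},\qquad \psi\ \propto\ \bigl(|0\cdots0\rangle+|1\cdots1\rangle\bigr)\otimes\xi.$$
This is a perfect finite-dimensional strategy.

It remains to decide whether the character exists. Write $s_e=(-1)^{a_e}$. The character exists exactly when $(\mathrm{id},1)$ lies outside the subgroup of $(F(D)/\gamma_d)^k\times\mathbb Z$ generated by $(\mathrm{id},2)$ and all $(e,a_e)$. Lemma 10 decides this. ∎

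## 4. The ternary lower bound

Assume that $R\subseteq D^3$ has no Abelian extension. For every $q\ge2$ we construct a non-redundant instance in which every variable occurs in exactly $q$ constraints. Disjoint copies of this instance give $\liminf_n\mathrm{NRD}(R,n)/n\ge q/3$, which proves Theorem 2.

### 4.1 A graph of tuples, and labelled polygons

The coset generated by $R$ in $(\mathbb Z^D)^3$ contains some $h\in D^3\setminus R$. So incidence vectors satisfy
$$\mathbf 1_h+\mathbf 1_{s_1}+\dots+\mathbf 1_{s_\ell}=\mathbf 1_{t_0}+\dots+\mathbf 1_{t_\ell}$$
for some $s_j,t_j\in R$, with repetitions allowed.

Make a black node for each term on the left and a white node for each term on the right. For each $i\in\{1,2,3\}$, choose a perfect matching of black nodes to white nodes whose tuples agree in coordinate $i$, and give it colour $i$. Let $M$ be the component of $h$ in this cubic multigraph.

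A *face* of $M$ is a two-coloured cycle. The graph $M^\circ=M-h$ is connected, because any two edges at $h$ lie on a face. All its nodes carry tuples of $R$. Fix a node $b$ of $M^\circ$.

A *polygon* will mean a polygon triangulated by diagonals, with its corners properly coloured $1,2,3$. Each side or diagonal gets the colour missing from its two ends. "Side" always means a boundary edge.

A *labelling* by a properly edge-coloured graph assigns a node to each triangle. Two triangles sharing a diagonal of colour $i$ must have labels that are equal or joined by an edge of colour $i$. Under a labelling by $M$ or $M^\circ$, each side or diagonal of colour $i$ has a well-defined *value*: the $i$-edge of $M$ at the label of an incident triangle.

Suppose the sides are partitioned into classes. A *state* of a class is an assignment of values to its sides. Define the *rank* of a state inductively.

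* The states given by the constant labelling $b$ have rank $0$.
* A state has rank at most $j+1$ if it is given by a labelling by $M^\circ$ whose states on all other classes have rank at most $j$. Call this labelling a *witness*.

**Proposition 11.** *There are a polygon $\Delta$, a root triangle bounded by three diagonals, a partition of the sides into classes, and a labelling $g_*$ by $M$ with these properties: only the root is labelled $h$, and every state of $g_*$ has finite rank.*

We first show how this gives the instances.

### 4.2 From one polygon to instances of large degree

Let $\tilde{\mathcal I}\to\mathcal I$ be a covering of graphs. For a set $\alpha$ of edges of $\mathcal I$ and a node $x$ of $\tilde{\mathcal I}$, write $\alpha(x)$ for the set of nodes reachable from $x$ along edges lying over $\alpha$. A *coset cycle* of length $n\geq2$ is a cyclic sequence $(x_j,\alpha_j)_{j\in\mathbb Z/n}$ such that, for every $j$,
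$$x_{j+1}\in\alpha_j(x_j),\qquad(\alpha_{j-1}\cap\alpha_j)(x_j)\ \cap\ (\alpha_j\cap\alpha_{j+1})(x_{j+1})=\emptyset.$$

**Theorem (Otto [Ot]).** *For every finite graph $\mathcal I$ and every $N$, some finite covering of $\mathcal I$ has no coset cycle of length between $2$ and $N$.*

In the terminology of [Ot], this is the existence of finite $N$-acyclic $\mathcal I$-groupoids. The covering is the Cayley graph of the groupoid.

**The instance.** Starting from the root of the dual tree of $\Delta$, recursively replace each child subtree by $q-1$ copies. This gives a $3$-partite hypertree $\Theta$. Its hyperedges are copies of triangles. Diagonals become vertices of degree $q$. Sides become vertices of degree $1$, which inherit their classes. Every labelling of $\Delta$ pulls back to $\Theta$.

Let $\tau_i$ be a permutation of the hyperedges of $\Theta$ that cyclically permutes those at each vertex of colour $i$. It has order $q$. Let $\Sigma=\langle\tau_1,\tau_2,\tau_3\rangle$, acting on the right.

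Form the $q$-regular $3$-partite hypergraph whose hyperedges are the elements of $\Sigma$ and whose vertices of colour $i$ are the cosets $\sigma\langle\tau_i\rangle$. Let $\mathcal I$ be its incidence graph. Let $\kappa\geq1$ bound the ranks of the states of $g_*$, and apply Otto's theorem with $N=2\kappa+2$. The cover $\tilde{\mathcal I}$ is the incidence graph of a $q$-regular $3$-partite hypergraph $H$. Put one $R$-constraint on each hyperedge.

**Tiles and blocks.** Fix a hyperedge $e$ of $H$, lying over $\sigma_0\in\Sigma$. The map $\sigma\mapsto\mathrm{root}\cdot\sigma_0^{-1}\sigma$ induces a homomorphism $H\to\Theta$ that sends $e$ to the root.

Call a vertex of $H$ *inner* if its image has degree $q$. At an inner vertex, the map is bijective on incident hyperedges. Every other vertex inherits a class from its image. These notions depend only on the image of the vertex in $\mathcal I$.

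A *tile* is a component of $\tilde{\mathcal I}$ after all non-inner vertices of $H$ are deleted. A tile covers the incidence tree of $\Theta$ with its leaves removed, so it is a copy of that tree. For a class $c$, a *$c$-block* is a component obtained by keeping the vertices of class $c$ as well. Each tile lies in exactly one $c$-block for each $c$.

Consider the bipartite incidence graph of tiles and blocks. It has no cycle with at most $N$ tiles. Indeed, consecutive blocks on a cycle have different classes. Let $\alpha_j$ consist of the edges of $\mathcal I$ at inner vertices and at vertices of the $j$-th block's class. Let $x_j$ be a hyperedge in the $j$-th tile. Then $(\alpha_{j-1}\cap\alpha_j)(x_j)$ is exactly that tile, so $(x_j,\alpha_j)_j$ is a coset cycle.

**The assignment.** Label the tile of $e$ by $g_*$, and explore outwards. Suppose a labelled tile gives a new block a state of rank $j>0$. Label all other tiles of that block by a witness for the state. Their remaining blocks receive states of rank less than $j$. Stop at blocks whose states have rank $0$.

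The exploration stays within distance $2\kappa+1$ of the first tile, so it explores a tree and no conflict occurs. Give all remaining tiles the constant label $b$.

Now all tiles in any $c$-block have the same state on $c$. Therefore every vertex of $H$ receives a single value, which is an edge of $M$ of the vertex's colour $i$. Assign to the vertex the common $i$-th coordinate of the two tuples at the ends of this edge.

The hyperedge $e$ receives $h$, and every other hyperedge receives a tuple of $R$. Since $e$ was arbitrary, $H$ is non-redundant. In particular, it has no repeated hyperedge.

### 4.3 Proof of Proposition 11

Orient the boundary of each polygon. The *fan* at a corner is the sequence of triangles containing it, read from the preceding side to the following side. The edges at a corner alternate between two colours. Under a labelling by $M$, a fan therefore traces a walk in a face, possibly with pauses.

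To attach a *strip* to a side of colour $i$, attach a path of triangles across successive edges of colours $i,i+1,i+2,\dots$, taken modulo $3$. Its *tip* is the corner that belongs only to its last triangle.

A walk starting at the label of the attaching triangle can be *laid* along any sufficiently long strip. Pause for the first two triangles, take each step at the next diagonal of its colour, and then stay at the endpoint. Only the first two triangles touch old corners, so this adds only pauses to old fans.

**Step 1: a boundary word in the commutator subgroup.** Orient each face of colours $\{i,i+1\}$ so that its $i$-edges go from black to white. Every edge of $M$ is traversed in opposite directions by its two faces. So the oriented faces sum to zero in $H_1(M)$.

We build a labelled polygon with one *special* corner for each face. The fan at that corner goes once around the face, in the chosen direction, and starts and ends at a node other than $h$.

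Begin with a root labelled $h$, oriented so that side $i$ follows side $i+1$. Let $h,t_1,\dots,t_m$ be the oriented $\{i,i+1\}$-face through $h$. Extend the corresponding fan across the root's $i$-edge by triangles labelled $t_1,\dots,t_m$. After doing this for all three values of $i$, that fan reads $t_m,h,t_1,\dots,t_m$, as required.

For each remaining face, attach a strip and lay along it a walk in $M^\circ$ to a node of the face, ending with three pauses. The last triangle has a corner whose edges have the two colours of the face. Extend the fan at that corner so that it goes once around the face. Either direction is available, by inserting one pause if necessary.

For each corner $u$, let $\phi_u$ be its fan walk, except that at special corners we let $\phi_u$ be the constant walk. Every $\phi_u$ lies in $M^\circ$. Fix a side $\varepsilon_0$, and let $\omega=\prod_u\phi_u$, in boundary order starting at $\varepsilon_0$.

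The product of the actual fan walks is the image of a tour of the dual tree, so it is null-homotopic in $M$. We obtain $\omega$ from it by deleting each oriented face once. Hence $\omega$ is null-homologous in $M$, and therefore in the subgraph $M^\circ$.

Choose a walk $w_0$ in $M^\circ$ from the label at $\varepsilon_0$ to $b$. In the free group $\Pi=\pi_1(M^\circ,b)$, write
$$w_0^{-1}\omega w_0=x_1x_2\cdots x_k,\tag{6}$$
where each $x_j$ is a basis element or its inverse. All exponent sums are zero. So we can match the indices into pairs $p<p'$ with $x_{p'}=x_p^{-1}$.

**Step 2: the polygon and its classes.** Attach a constantly labelled strip, if needed, to obtain more than $k$ sides. Call the result $\Delta_0$. Attach constantly labelled strips of length $\ell_1$ to $k$ of its sides, obtaining $\Delta_1$. Nothing is attached to $\varepsilon_0$ in these two operations, and they change $\omega$ only by pauses. Let $u_1,\dots,u_k$ be the new tips in boundary order.

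Obtain $\Delta$ by attaching an *outer strip* of length $\ell_2$ to every side of $\Delta_1$. The outer tips cut the boundary of $\Delta$ into arcs $A_u$, one for each corner $u$ of $\Delta_1$. The classes are:

* $A_{u_p}\cup A_{u_{p'}}$ for each matched pair;
* $A_u$ for every other corner $u$.

We will choose $\ell_1$ first, and then $\ell_2$.

A *scheme* is a labelling of $\Delta_1$ together with, for each side $\varepsilon$, a reduced walk $w_\varepsilon$ in $M^\circ$ from the label at $\varepsilon$ to $b$. Laying these walks along the outer strips gives a labelling of $\Delta$. If the corner $u$ lies between sides $\varepsilon$ and $\varepsilon'$, the values on $A_u$ depend only on $w_\varepsilon$ and $w_{\varepsilon'}$. Put
$$\mu_u=w_\varepsilon^{-1}\phi_uw_{\varepsilon'}\in\Pi.$$
For the labelling of $\Delta_1$ just constructed, $\phi_u$ is as in Step 1. For labellings by $M^\circ$, it is the actual fan walk.

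Given the labelling and $w_{\varepsilon_0}$, we may prescribe the elements $\mu_u$ freely, provided that
$$\prod_u\mu_u=w_{\varepsilon_0}^{-1}\Bigl(\prod_u\phi_u\Bigr)w_{\varepsilon_0}.$$
The remaining walks are then determined successively around the boundary.

**Step 3: the labellings.** Define $g_*$ using the labelling already constructed, with $w_{\varepsilon_0}=w_0$. Prescribe $\mu_{u_j}=x_j$, and $\mu_u=1$ at all other corners. This is allowed by (6). Let $\alpha_j,\beta_j$ be the resulting walks on the sides before and after $u_j$. They do not depend on $\ell_1$, and $\alpha_j^{-1}\beta_j=x_j$.

For each matched pair $p<p'$ we define a scheme $g_{pp'}$ that avoids $h$. Label all of $\Delta_0$ by $b$, and let $w_{\varepsilon_0}$ be trivial. Put $\eta_j=x_p$ if $p<j\le p'$, and $\eta_j=1$ otherwise. Along the strip with tip $u_j$, lay the walk
$$\delta_j=\begin{cases}\eta_j\alpha_j^{-1},&j\in\{p,p'\},\\ \eta_j,&\text{otherwise.}\end{cases}$$
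Fix $\ell_1$ large enough for all these walks, over all pairs.

Prescribe $\mu_{u_p}=x_p$ and $\mu_{u_{p'}}=x_p^{-1}$, with all other $\mu_u$ trivial. This is allowed because the product of the fan walks is null-homotopic in $M^\circ$.

The walk on the side preceding $u_j$ is $\delta_j^{-1}\eta_j$. Thus the two walks at $u_j$ are $\alpha_j,\beta_j$ for $j\in\{p,p'\}$, and are trivial for the other $j$. So $g_{pp'}$ has the same state as $g_*$ on the class of its own pair, and has rank-$0$ states on the classes of the other pairs.

**Step 4: finite rank.** Let $T$ be the universal covering tree of $M^\circ$, with a node $o$ over $b$.

*Claim. If a labelling $g$ of $\Delta$ by $T$ labels the last triangle of every outer strip by $o$, then all states of its projection to $M^\circ$ have finite rank.*

Induct on the size of the subtree of labels. If that subtree is $\{o\}$, all states have rank $0$. Otherwise choose a leaf $z\ne o$ of the subtree, joined to its neighbour $z'$ by an edge of colour $i$.

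The triangles labelled $z$ form a disjoint union of full fans at corners of colour $i$. Any of these fans can be relabelled $z'$, independently of the others. On the boundary, this changes only the values of the two sides at that corner. The corner is not an outer tip, so these two sides belong to the same class.

Relabel all these fans to obtain $g'$. Its states have finite rank by induction. For a given class $c$, relabel instead only the fans whose two sides are outside $c$. The result agrees with $g$ on $c$ and with $g'$ on every other class. It witnesses that the state of $g$ on $c$ has finite rank. This proves the claim.

Now take one of the schemes $g_*$ and $g_{pp'}$, and a corner $u\notin\{u_1,\dots,u_k\}$. Label the fan at $u$ in $\Delta_1$ by $\phi_u$, and keep the labels on the two adjacent outer strips. Since $\mu_u=1$, these labels lift to $T$ with both strips ending at $o$.

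Give every other triangle of $\Delta_1$ the label of the nearest triangle of this fan in the dual tree. Along every other outer strip, lay the path in $T$ to $o$. Only finitely many walks occur in all these constructions, and none depends on $\ell_2$. Choose $\ell_2$ large enough for all of them.

The resulting labelling has the original values on $A_u$. By the claim, that state has finite rank.

Thus every class consisting of a single arc has a state of finite rank, in $g_*$ and in every $g_{pp'}$. By Step 3, $g_{pp'}$ is then a witness of finite rank for the state of $g_*$ on $A_{u_p}\cup A_{u_{p'}}$. This proves Proposition 11, and hence Theorem 2. ∎

## 5. What remains open

We have not shown that linear non-redundancy forces a Mal'tsev extension when $r\ge4$. The constant in Theorem 1 depends on $R$, so the uniform hypergraph conjecture [BGP, Conjecture 1.7] also remains open for $r\ge4$. We give no estimate for $d(r)$, and no explicit rate of growth in Theorem 2.
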